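# Query Complexity of Connected Envy-Free Cake Cutting

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how many Robertson–Webb queries are needed to cut a cake into connected pieces so that no agent envies another by more than $\varepsilon$. For $n$ agents with additive valuations, with $n$ at least an absolute constant and $\varepsilon\le c/n$, the deterministic query complexity is $\Theta(n/\varepsilon)$. Randomization saves at most a factor polylogarithmic in $1/\varepsilon$.

## 1 Introduction

Cake cutting is the standard model for sharing a divisible resource among agents with different tastes. One of its central theorems says that the cake $[0,1]$ can always be cut into $n$ intervals, one per agent, so that nobody prefers the interval of somebody else [16]. No finite protocol finds such a division exactly, even for three agents [17]. One therefore allows envy $\varepsilon$ and asks how many questions the agents must answer.

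The obvious protocol learns every valuation up to error $\varepsilon$ and uses $O(n/\varepsilon)$ queries. For few agents one can do exponentially better. Deng, Qi and Saberi [4] gave a protocol with $\mathrm{polylog}(1/\varepsilon)$ queries for three agents with monotone valuations, and asked about four or more. For additive valuations, Brânzei and Nisan [2] proved the $O(n/\varepsilon)$ upper bound and an $\Omega(\log(1/\varepsilon))$ lower bound. They conjectured that four agents already require $\Omega(1/\varepsilon)$ queries. Hollender and Rubinstein [11] refuted this with a polylogarithmic protocol for four monotone agents. The polynomial lower bounds in [4, 11] need preferences that are not monotone.

These works leave open whether polylogarithmically many queries suffice for every fixed number of additive agents. We show that they do not. Once $n$ exceeds an absolute constant, the obvious protocol is optimal in both $n$ and $\varepsilon$. The construction also gives a nearly linear communication lower bound, and PPAD-hardness for piecewise-constant densities.

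Our starting point is the adversary that Babichenko and Barman [1] designed for correlated equilibria. It labels the edges of a graph antisymmetrically, so a counting argument forces some vertex to be exceptional. It then keeps that vertex inside the giant component of the unqueried vertices, which exists by expansion. On a bounded-degree expander this adversary survives linearly many queries. Most of our work is to show that constantly many additive agents can encode such a graph with $\Omega(1/\varepsilon)$ vertices.

Several other ingredients have precedents. Giant-component and hidden-path adversaries go back to [15] and [10]. Drawing a graph in the plane to obtain a fixed-point problem is due to Chen and Deng [3]. Cut positions were used to simulate circuits in consensus halving [6]. Our randomized bound adapts the path-deletion arguments of [8, 9]. Our comparisons are with the cake-cutting literature known to us, which may omit very recent preprints.

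## 2 Notation and Preliminaries

Agent $i$ has a valuation $v_i$, a probability measure on $[0,1]$ with a density.

**Definition 1.** A *connected division* makes $n-1$ cuts and gives one resulting interval to each agent. It is *$\varepsilon$-envy-free* if no agent values another interval more than $\varepsilon$ above her own.

An *evaluation query* returns $v_i([0,x])$. A *cut query* returns the least $x$ at which $v_i([0,x])$ reaches a given value. A Robertson–Webb query with an arbitrary left endpoint costs two of these, so we consider only these two types. Randomized protocols must succeed with probability at least $2/3$.

**Remark 1.** Ask each agent for her quantiles at the multiples of $\varepsilon/4$ and interpolate linearly. This changes the value of any interval by at most $\varepsilon/2$. An envy-free connected division for the interpolated valuations is thus $\varepsilon$-envy-free. This is the $O(n/\varepsilon)$ bound of [2].

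We write $[t]_a^b=\min\{b,\max\{a,t\}\}$.

Let $m$ be a power of two, $N=m^2=2^h$, and $V=\{1,\dots,N\}$. We name each $i\in V$ in two further ways. The first is the $h$-bit string of $i-1$. The second is the pair $(a,b)\in\{0,\dots,m-1\}^2$ with $i=am+b+1$ for even $a$, and $i=am+m-b$ for odd $a$. Note that $a$ and $b$ change by at most one when $i$ does.

Define maps $\sigma_1,\dots,\sigma_{12}:V\to V$. Eight of them send $(a,b)$ to
$$(a\pm2b,\,b),\quad(a\pm(2b+1),\,b),\quad(a,\,b\pm2a),\quad(a,\,b\pm(2a+1))\pmod m .$$
The other four delete a bit at one end of the string and add a bit at the other end. Let $\Gamma$ be the simple graph in which the neighbors of $i$ are the vertices $\sigma_l(i)\ne i$.

**Definition 2.** A *$B$-flow* is a function $f:V^2\to\mathbb Z$, supported on the edges of $\Gamma$, with $f(u,v)=-f(v,u)$ and $|f|\le B$. A vertex $w$ is *unbalanced* if $\sum_v f(w,v)\ne\mathbf 1[w=1]$. A *vertex query* at $w$ reveals $f(w,\cdot)$.

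**Remark 2.** Since $\sum_{w,v}f(w,v)=0$, every flow has an unbalanced vertex.

The next lemma plays the role of the giant-component lemma of [1].

**Lemma 1.** If $Q\subset V$ and $|Q|\le N/20$, then $\Gamma-Q$ has a component with more than $N/2$ vertices.

*Proof.* The first eight maps define the Margulis–Gabber–Galil multigraph. It is $8$-regular with second eigenvalue at most $5\sqrt2$ [12, Section 8]. By Cheeger's inequality, at least $\frac12(8-5\sqrt2)|X|\ge0.46|X|$ of its edges leave any set $X$ with $|X|\le N/2$. If all components of $\Gamma-Q$ were this small, then $8|Q|\ge0.46(N-|Q|)$. This fails for $|Q|\le N/20$. ∎

## 3 Lower Bound

**Theorem 1.** There are absolute constants $n_0$ and $c>0$ such that, for all $n\ge n_0$ and $0<\varepsilon\le c/n$, finding a connected $\varepsilon$-envy-free division among $n$ additive agents requires

1. $\Omega(n/\varepsilon)$ queries for deterministic protocols;
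2. $\Omega\big(n/(\varepsilon\,\mathrm{polylog}(1/\varepsilon))\big)$ queries for randomized protocols.

By Remark 1 the first bound is tight. The proof has two further consequences.

**Corollary 1.** Fix a sufficiently large $n$, and suppose each additive agent knows only her own valuation. A randomized protocol whose transcript specifies a connected $\varepsilon$-envy-free division must communicate $\Omega\big(1/(\varepsilon\,\mathrm{polylog}(1/\varepsilon))\big)$ bits.

**Corollary 2.** When $n$ is part of the input, finding an exactly envy-free connected division for explicitly given piecewise-constant densities is PPAD-hard.

The proof has three parts. We first show that unbalanced vertices are hard to find. We then express that problem by constantly many equations involving only functions of one variable, since an additive valuation is itself such a function. Finally, we build a cake whose envy-free divisions solve $\Omega(n)$ such systems at once.

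### 3.1 The Adversary

**Lemma 2.** An adversary can answer $\lfloor N/20\rfloor$ vertex queries so that, at every moment, the answers agree with a $1$-flow whose only unbalanced vertex is unqueried.

*Proof.* Let $W_t$ be the component given by Lemma 1 after $t$ queries, so $W_0=V$. The sets $W_t$ and $W_{t+1}$ intersect, hence $W_{t+1}\subseteq W_t$.

The adversary maintains a simple path from vertex $1$ whose last vertex is its only vertex in $W_t$. Initially the path is the vertex $1$. On query $t+1$, it extends the path by a shortest path inside $W_t$ to $W_{t+1}$. It then answers according to the unit flow along the path. New edges have both ends in $W_t$, so earlier answers remain valid. Only the last vertex of the path is unbalanced. ∎

**Lemma 3.** Let $N$ be large and $B\ge h(h+1)$. There is a distribution on $B$-flows under which every algorithm with at most $N/(100B)$ vertex queries finds an unbalanced vertex with probability at most $0.52$.

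*Proof.* Let $P(u,v)$ be the unit flow along the $h$-step walk from $u$ that appends the bits of $v$ one by one. For a uniformly random permutation $\rho$ of $V$, put
$$f_\rho=\sum_{a\ne1}P(\rho(a),a).$$
Its only unbalanced vertex is $\rho(1)$.

Call $\rho$ *good* if these walks visit each vertex at most $h(h+1)$ times in total. The walk ending at $a$ is at a given vertex after $t$ steps exactly when $a$ lies in a certain set of size $2^{h-t}$ and $\rho(a)$ lies in a certain set of size $2^t$. This happens for $h$ or more values of $a$ with probability at most $\binom{2^{h-t}}h(2^t/N)^h\le1/h!$. Thus $\rho$ is good with probability at least $1-N(h+1)/h!\ge0.99$. Our distribution is that of $f_\rho$ conditioned on $\rho$ being good.

Choose $a\neq1$ uniformly and put $f_{\rho,a}=f_\rho-P(\rho(a),a)$. Exchanging $\rho(1)$ and $\rho(a)$ does not change $f_{\rho,a}$. So every map $\mathcal A$ from flows to vertices satisfies
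$$\Pr[\mathcal A(f_{\rho,a})=\rho(1)\mid\rho\text{ good}]\le0.5/0.99<0.506.\tag{1}$$
For good $\rho$, the queries that a deterministic algorithm makes on $f_\rho$ meet at most $N/100$ walks. For all other $a$ it has the same output on $f_\rho$ and $f_{\rho,a}$. Its success probability is therefore at most $0.506+0.011$. Averaging extends this to randomized algorithms. ∎

### 3.2 From Flows to Equations

Let $D:[0,U]^d\to[-1,1]^d$. Call $z$ a *$\delta$-rest point* of $D$ if, for every $j$,
$$D_j(z)>\delta\Rightarrow z_j=U,\qquad D_j(z)<-\delta\Rightarrow z_j=0.$$

Let $S(t)=[\frac12+4t]_0^1$. Then $S(t)+S(-t)=1$, and $S(t)\in\{0,1\}$ for $|t|\ge1/8$. Given a flow $f$, put $U=N+1$. For $(x,t)\in[0,U]^2$ write $y=x+t$ and define
$$\theta=S(x)S(1-y)+\sum_{1\le u<v\le N}f(u,v)\,S(x-u)\,S(v-y),\tag{2}$$
$$D_f(x,t)=-(\cos\omega,\ \sin\omega),\qquad\omega=2\pi\theta+\pi/4.$$

**Lemma 4.** If $(x,t)$ is a $\frac1{50}$-rest point of $D_f$, then a vertex nearest to $x$ is unbalanced.

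*Proof.* Write $D=D_f(x,t)$ and $\delta=1/50$. If $x=U$ or $t=U$, then $\theta=0$. Both coordinates of $D$ are then below $-\delta$, which forces $x=t=0$, a contradiction. Hence $D_1,D_2\le\delta$. Since $D$ is a unit vector, one coordinate is below $-\delta$, so $x=0$ or $t=0$.

Suppose $x=0$. Then $\theta=S(1-t)/2$ and $\omega\in[\pi/4,5\pi/4]$. If $t=0$, then $\omega=5\pi/4$. If $t>0$, then $|D_2|\le\delta$, so $|\omega-\pi|<0.03$. Both cases give $D_1>\delta$, a contradiction.

Thus $x>0$ and $t=0$, with $|D_1|\le\delta$ and $D_2<0$. It follows that the fractional part of $\theta$ lies in $(0,1/4)$. For $x\le1/2$ we have $\theta=S(x)\in[1/2,1]$, and for $x\ge N+1/2$ we have $\theta=0$. So a nearest vertex $w$ satisfies $|x-w|\le1/2$, and (2) gives
$$\theta\equiv S(x-w)\Big(\sum_vf(w,v)-\mathbf 1[w=1]\Big)\pmod1 .$$
As $\theta$ is not an integer, $w$ is unbalanced. ∎

A *program* for $D$ takes real inputs $y_1,\dots,y_d$ and computes
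$$y_k=\sum_{j<k}g_{kj}(y_j),\qquad d<k\le K,$$
where the *gates* $g_{kj}$ are functions on $\mathbb R$. Its last $d$ variables must equal $D([y_1]_0^U,\dots,[y_d]_0^U)$.

**Lemma 5.** Let $B\ge2$ and let $f$ be a $B$-flow. Then $D_f$ has a program with $K=O(1)$ whose gates are $L$-Lipschitz and bounded by $LN$, where $B\le L\le B^{O(1)}$. Each gate that depends on $f$ is bounded by $B$, vanishes outside $[-1,N+2]$, and is determined on any interval of length $2$ by three vertex queries.

*Proof.* **Comparisons.** A *test* on $(i,j)\in\mathbb Z^2$ is a condition $\gamma(i)+\gamma'(j)\ge1$, where $\gamma,\gamma'$ are integer-valued, $O(1)$-Lipschitz and bounded by $O(N)$. Any condition on $i$ alone, or on $j$ alone, is a test.

The condition "$i\in V$ and $\sigma_l(i)>j$" is a Boolean combination of $O(1)$ tests, and the same holds with $=$ or $<$. Indeed, before reduction modulo $m$, the coordinates given by the first eight maps are $3$-Lipschitz in $i$. Split into cases according to the $O(1)$ possible multiples of $m$ subtracted, the parity of $a(j)$, and whether $j<1$ or $j>N$. Then compare coordinates. Each of the other four maps is a $2$-Lipschitz function minus either $0$ or $N$, and we split into these two cases.

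**A local formula.** Let $F_l(i)=f(i,\sigma_l(i))$ if $\sigma_l(i)>i$, and $G_l(j)=f(\sigma_l(j),j)$ if $\sigma_l(j)<j$. If several indices $l$ give the same neighbor, keep only the first. All other entries, including those outside $V$, are zero.

Suppose $|x-i|\le3/4$ and $|y-j|\le3/4$ for integers $i,j$. Put $\alpha=S(x-i)$ and $\beta=S(j-y)$. Modulo $1$, the sum over $u<v$ in (2) equals
$$\sum_{l=1}^{12}\Big(\alpha F_l(i)\mathbf 1[\sigma_l(i)>j]+\alpha\beta F_l(i)\mathbf 1[\sigma_l(i)=j]+\beta G_l(j)\mathbf 1[\sigma_l(j)<i]\Big).\tag{3}$$

**The program.** First clip the inputs to obtain $x$ and $t$, and compute $y$. Fix parities $p,q$ for $i,j$. Turn each function of $i$ above into a gate that takes its value throughout $[i-\frac34,i+\frac34]$ for every $i$ of parity $p$, and is linear in between. On these intervals $\alpha$ agrees with a $2$-periodic Lipschitz gate. Treat $j$ and $\beta$ likewise.

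A test is computed as $[\gamma+\gamma']_0^1$. Products, and hence Boolean operations, use $ab=((a+b)^2-(a-b)^2)/4$. All factors are $O(B)$, and we truncate linear and quadratic gates outside the ranges that occur. Evaluating (3), adding $S(x)S(1-y)$, and applying sine and cosine gives a vector $D^{pq}$. It equals $D_f$ whenever $x$ and $y$ are within $3/4$ of integers of parities $p$ and $q$.

Let $\chi_0+\chi_1=1$ be a periodic Lipschitz partition of unity, with $\chi_p$ supported within $3/4$ of the integers of parity $p$. Then $D_f=\sum_{p,q}\chi_p(x)\chi_q(y)D^{pq}$. Only the gates made from $F_l$ and $G_l$ depend on $f$, and they have the stated properties. ∎

**Definition 3.** A *system* of radius $R$ has one equation $y_k=\sum g(y_j)$ for each of its variables. Each *term* $g(y_j)$ is a $\frac12$-Lipschitz function of one variable, and a variable may be read by several terms of an equation. The sup norms of all terms add up to at most $R/2$. The *shape* records the equation and the variable of each term. An *$\eta$-solution* satisfies every equation up to error $\eta$.

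**Lemma 6.** Suppose $D$ has a program with $K$ variables whose gates are $L$-Lipschitz and bounded by $A$, where $L\ge1$ and $A\ge\max\{U,1\}$. There is a system with $K$ variables, at most $4K^2$ terms and radius $8K^2A$ with the following property. If $\hat y$ is an $\eta$-solution and $\eta\le\delta(4L)^{-K}/2$, then $z=([\hat y_j]_0^U)_{j\le d}$ is a $\delta$-rest point.

*Proof.* Put $\kappa_k=1$ for $k\le d$, and $\kappa_k=(2L)^{d-k}$ for $k>d$. The equations are
$$\hat y_k=\sum_{j<k}\kappa_k\,g_{kj}(\hat y_j/\kappa_j)\qquad(k>d),$$
$$\hat y_j=\tfrac12[\hat y_j]_0^U+\tfrac12[\hat y_j]_0^U+\tfrac12[\hat y_{K-d+j}]_{-1}^1\qquad(j\le d).$$
Every term is $\frac12$-Lipschitz and bounded by $A$. Let $y_k$ be the exact values of the program on input $\hat y_1,\dots,\hat y_d$. Induction gives $|\hat y_k-\kappa_ky_k|\le2^{k-1}\eta$. With $\kappa=\kappa_{K-d+j}$, we obtain
$$|\hat y_j-z_j-\kappa D_j(z)/2|\le2^K\eta\le\kappa\delta/2 .$$
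If $D_j(z)>\delta$, then $\hat y_j>z_j$, so $z_j=U$. The other case is symmetric. ∎

### 3.3 From Equations to Cakes

**Lemma 7.** For every shape with $K$ variables and $T$ terms there are $s=O(K+T)$ and $C=2^{O(s)}$ with the following property. Let $n\ge2s$ and $\nu=\lfloor n/s\rfloor-1$, and take any $\nu$ systems of this shape and radius $R$. There are $n$ additive valuations such that every connected $\varepsilon$-envy-free division with $0\le\varepsilon\le1/(Cn)$ yields $CR\varepsilon$-solutions to at least $95\%$ of the systems. The rule for reading off the solutions depends only on $n$, $R$ and the shape.

*Proof.* We arrange the agents in a cycle, so that each wants two pieces and each piece is wanted by two agents. The differences between the two values will sum to zero around the cycle. Envy-freeness then forces most agents to be nearly indifferent, and these indifferences are our equations.

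**Stations and transfers.** There are $n$ *stations* $0,\dots,n-1$ in cyclic order. Agent $i$ has two *homes*, stations $i$ and $i+1$.

A *transfer* consists of a *source* station $r$, a *terminal* station $r'$, a sign $\xi=\pm1$, and a function $\varphi$. This function is nondecreasing, $1$-Lipschitz, bounded by $R$, and constant on each side of $[-R,R]$. If $\xi=+1$, the *giver* is agent $r$ and the *receiver* is agent $r'-1$. If $\xi=-1$, they are agents $r-1$ and $r'$. A station belongs to at most one transfer, and is otherwise *idle*.

Add zero terms so that every variable is read by some term. Each system gets a *segment* of consecutive stations. It consists of an idle station, then one *chamber* per variable, then a *dump*. Write $\bar t=[t]_{-R}^R$. In order, chamber $j$ contains:

- a *reset*, which is a source with sign $+1$, function $\varphi(t)=\bar t$, and terminal in the dump;
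- an idle station, and then the terminals assigned to this chamber, each followed by an idle station (the last idle station is the *probe*);
- two *taps* for each term that reads $y_j$.

A tap is a pair of consecutive sources with the same function and with signs $+1,-1$, in this order. For a term $g(y_j)$ in equation $k$, the two taps use the functions
$$\varphi^\pm(t)=\tfrac12\big(\bar t\pm g(\bar t)\big),$$
whose slopes on $[-R,R]$ lie in $[1/4,3/4]$. The positive transfer of the $\varphi^+$ tap and the negative transfer of the $\varphi^-$ tap have their terminals in chamber $k$. The other two have theirs in the dump. The dump lists its terminals, each preceded by an idle station.

Let $s$ be the length of such a segment. After the $\nu$ segments, between $s$ and $2s-1$ stations remain. They form a last, entirely idle segment.

**The cake.** Put $M=13sR$ and $\Lambda=100\cdot2^{4s+4}M$. Each station has a *block* of cake with local coordinates $[-M,\Lambda]$, except that station $0$ has $[0,\Lambda]$. We concatenate the blocks segment by segment.

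Within the segment of a system, the idle blocks come first, in order. Then come the pairs (terminal, source) of the transfers, beginning with one whose terminal is in a chamber. In the last segment we list the first, third, fifth, … blocks, followed by the second, fourth, … blocks.

Thus block $0$ is leftmost, and each source immediately follows its terminal. Moreover, *the two homes of an agent are never adjacent on the cake*. For the segment of a system this holds because, in the cyclic order, terminals have only idle neighbors and no two idle stations are consecutive. Stations adjacent on the cake are within distance $2s$ on the cycle.

**Valuations.** Each agent starts with density $1$ on her two home blocks. For every transfer we make these changes:

- On $[-R,R]$ in the source block, subtract $\varphi'$ from the giver's density and add it to the receiver's.
- On $[\Lambda/2,\Lambda/2+R]$ in the source block, add $\varphi(R)/R$ to the giver's density.
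- On $[\Lambda/2,\Lambda/2+R]$ in the terminal block, add $\varphi(-R)/R$ to the receiver's density.

All densities lie in $[0,2]$. The changes to one agent's density have $L^1$ norm at most $6R$, and her total value is at most $3\Lambda$. We use these units and rescale only at the end. So fix a division with envy at most $\tau=3\Lambda\varepsilon$. We take $C=7200s^2\Lambda/R$, which ensures $n\tau\le R/8$.

**Step 1: no piece is short.** Call an agent *poor* if she values her piece at most $\Lambda/10$. If agent $q$ is poor, every piece meets the part $[R,\Lambda]$ of block $q$ in length at most $\Lambda/10+\tau+R<\Lambda/9$. At least seven pieces of positive length therefore lie inside this part. Only two agents value it, so five of these pieces belong to poor agents.

Different poor agents $q$ give disjoint sets of five poor agents. Hence there are none, and every piece has length at least $\Lambda/20$.

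**Step 2: each block lies almost entirely in a piece of its own.** There are $n-1$ cuts, so some block $b_0$ lies inside one piece. One of its two home agents, say $a_1$, does not own that piece. Starting with $a_1$, go around the cycle, so that agent $a_j$ has homes $b_{j-1},b_j$, and $b_n=b_0$.

Let $\lambda_j$ be the length of block $b_j$ outside the piece of $a_j$, and let $\lambda_0=0$. Agent $a_j$ values her piece at most $\lambda_{j-1}+\Lambda+M-\lambda_j+6R$. She values another piece at least $\Lambda-\lambda_{j-1}-6R$. Therefore
$$\lambda_j+2M\le2(\lambda_{j-1}+2M).\tag{4}$$

This estimate is useful only for $O(s)$ steps, so we need a sharper one. Let $J\le n$ be maximal with $\lambda_1,\dots,\lambda_J\le\Lambda/100$. For $q=b_j$ with $1\le j\le J$, let $P_q$ be the piece of $a_j$. Write its intersection with block $q$ as $[p_q,\Lambda-e_q]$, and put $\ell_q=p_q+e_q$.

Call $q$ *settled* if it and its neighbors on the cake all belong to $\{b_1,\dots,b_J\}$. In that case $P_q$ reaches at most $\Lambda/100$ into each neighboring block. By Step 1 it abuts the pieces of those blocks. For either home agent $i$ of a settled station $q$, integrating the densities gives
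$$v_i(P_q)=\Lambda-\ell_q+\begin{cases}\varphi(p_r)&\text{if $i$ is the giver of a transfer with source $r=q$},\\ \varphi(p_r)&\text{if $i$ is the receiver of a transfer from $r$ to $q$},\\0&\text{otherwise.}\end{cases}$$
No other mass of agent $i$ meets $P_q$, because her homes are not adjacent on the cake, and her remaining mass lies near the left ends of the blocks that follow them.

So if both homes of $i$ are settled, then
$$\Delta_i:=v_i(P_{i+1})-v_i(P_i)=\ell_i-\ell_{i+1}+E_i,\tag{5}$$
where each transfer contributes $-\xi\varphi(p_r)$ to $E_i$ at its giver and $\xi\varphi(p_r)$ at its receiver. These two agents belong to the same segment. In a sum over consecutive agents, all contributions thus cancel except in the two end segments. A segment has at most $s/2$ transfers, so such a sum satisfies
$$\Big|\sum E_i\Big|\le sR.\tag{6}$$

Suppose $J<n$. If $J\le4s$, then (4) gives $\lambda_{J+1}\le2^{4s+2}M$. Otherwise, $b_j$ is settled for $2s<j\le J-2s$. Add the envy constraints of the agents between these stations, and use (5) and (6). This gives
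$$\lambda_{J-2s}\le\lambda_{2s+1}+M+sR+n\tau\le\lambda_{2s+1}+2M,$$
where the term $M$ allows for the shorter block $0$. Applying (4) for $2s+1$ steps at each end gives $\lambda_{J+1}\le2^{4s+4}M=\Lambda/100$. Both cases contradict the choice of $J$. Hence $J=n$, and every station is settled.

**Step 3: most agents are nearly indifferent.** Summing (5) around the cycle gives $\sum_i\Delta_i=0$. Either every agent $i$ owns $P_i$, so that all $\Delta_i\le\tau$, or every agent $i$ owns $P_{i+1}$, so that all $\Delta_i\ge-\tau$. In both cases
$$\sum_i|\Delta_i|\le2n\tau\le R/4.\tag{7}$$

Since $\ell_0\ge0$, (5)–(7) give $\ell_q\ge-(s+1)R>-M$ for all $q$. If some $e_q$ were positive, take the rightmost such block. It is not the last block, and its successor would have $\ell=-M$. Thus all $e_q$ vanish. We obtain $p_0=0$ and
$$p_{i+1}=p_i+E_i-\Delta_i.\tag{8}$$
In particular, $|p_q|\le R/4$ at the first station $q$ of every segment.

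Put $\eta_0=120s\tau$, so that $\eta_0\le R/(20s)$. Since $\nu\ge n/(3s)$, (7) shows that in at least $95\%$ of the $\nu$ segments the sum of the $|\Delta_i|$ is at most $\eta_0$. Fix such a segment.

**Step 4: reading the solution.** Let $y_j$ be the value of $p$ at the probe of chamber $j$. It can be read from the piece that contains the midpoint of that block.

For a tap at stations $r,r+1$, equation (8) says
$$p_{r+1}-\varphi(p_{r+1})=p_r-\varphi(p_r)-\Delta_r .$$
The function $t-\varphi(t)$ has slope at least $1/4$, so $|p_{r+1}-p_r|\le4|\Delta_r|$. Consequently, at every tap of chamber $j$, and at the next reset if there is one, $p$ is within $4\eta_0$ of $y_j$.

We claim that $|p|\le R$ at every reset. This holds at the first one by Step 3. Suppose it holds at the reset $r$ of chamber $k$. Then (8) gives $p_{r+1}=-\Delta_r$. From there to the probe, each terminal adds the quantity $\xi\varphi$ of its transfer, evaluated at the source. Since $\varphi^+(t)-\varphi^-(t)=g(\bar t)$, we get
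$$\Big|y_k-\sum g(\bar y_j)\Big|\le\eta_0+4s\eta_0\le5s\eta_0,$$
where the sum runs over the terms of equation $k$. Thus $|y_k|\le R/2+5s\eta_0\le3R/4$, and the claim follows for the next reset.

We conclude that $\bar y_j=y_j$ for all $j$. So $y$ solves the system with error $5s\eta_0=1800s^2\Lambda\varepsilon\le CR\varepsilon$. ∎

### 3.4 Proof of the Main Result

*Proof of Theorem 1.* Let $B\ge2$. Apply Lemmas 5 and 6 to $B$-flows $f^1,\dots,f^\nu$, and build the cake of Lemma 7. The shape is fixed, so $s$ and $C$ are absolute constants and $\nu=\Omega(n)$. We set $n_0=2s$. The radius is $R=B^{O(1)}N$, and Lemma 6 with $\delta=1/50$ tolerates error $B^{-O(1)}$.

We may therefore take $N$ to be the largest power of four below $1/(\varepsilon B^{C'})$, for a suitable absolute constant $C'$. By Lemma 4, every connected $\varepsilon$-envy-free division then names one vertex for each flow, and at least $95\%$ of these vertices are unbalanced. The naming rule does not depend on the flows. We choose $c\le1/C$ small enough that $N$ is large in both cases below.

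**Simulating queries.** A term that depends on a flow has the form $g(t)=\kappa_kg_{kj}(t/\kappa_j)$. By Lemma 5 it satisfies $g(\pm R)=0$ and $|g|\le\kappa_kB\le\kappa_j$. Three vertex queries determine it on any interval of length $2\kappa_j$.

Since $g(\pm R)=0$, an agent's cumulative value is independent of the flows outside the zones $[-R,R]$ of the corresponding sources. In particular, so is her total value. Inside such a zone, her cumulative value is a known constant plus the strictly increasing function $(t\pm g(t))/2$. An evaluation query needs one value of $g$. A cut query solves $t\pm g(t)=\beta$ for a known $\beta$, and the solution lies within $\kappa_j$ of $\beta$. So each cake query costs at most three vertex queries.

**Deterministic protocols.** Take $B=2$, so $N=\Omega(1/\varepsilon)$. Run one adversary from Lemma 2 for each flow. An adversary that exhausts its budget keeps its current flow from then on.

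If the protocol stops within $\nu N/300$ queries, at least half of the adversaries have received at most $N/50$ vertex queries. Give each of them its named vertex as one more query, and then fix all the flows. The resulting valuations agree with every answer, yet at least half of the named vertices are balanced. So the output is not $\varepsilon$-envy-free. A correct protocol thus needs more than $\nu N/300=\Omega(n/\varepsilon)$ queries.

**Randomized protocols.** Take $B=\Theta(\log^2(1/\varepsilon))$ to be a power of two large enough that $B>h(h+1)$. Suppose a protocol uses $Q$ queries. Given a flow from the distribution of Lemma 3, place it at a uniformly random index, and sample the other flows independently from the same distribution.

The vertex named for our flow is unbalanced with probability at least $\frac23\cdot0.95>0.63$. Our flow receives at most $3Q/\nu$ vertex queries in expectation. Stopping if it would receive more than $30Q/\nu$ leaves success probability above $0.53$. Lemma 3 now gives $30Q/\nu>N/(100B)$, so $Q=\Omega\big(n/(\varepsilon B^{C'+1})\big)$. ∎

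*Proof of Corollary 1.* We use the following theorem [8, 13]. The *critical block sensitivity* of a total search problem on bit strings is the minimum, over functions that solve it, of their largest block sensitivity at an input with a unique solution. There is a constant-size two-party gadget such that, if each input bit is given by a copy of the gadget, the randomized communication complexity is at least a constant times this quantity.

Choose $B$ as in the randomized case. Encode each $f(u,v)\in[-B,B)$ with $u<v$ by $\log_2(2B)$ bits. Let $\mathcal A$ return an unbalanced vertex of every flow. By (1), some good $\rho$ has $\mathcal A(f_{\rho,a})\ne\rho(1)=\mathcal A(f_\rho)$ for at least $0.4(N-1)$ values of $a$. Each walk meets at most $(h+1)B$ others, so $N/B^{O(1)}$ of these walks are pairwise disjoint. Thus the two-party problem needs $N/B^{O(1)}$ bits.

Each entry of the tables $F_l,G_l$ in Lemma 5 now has the form $\psi(H\alpha+\beta)$. Here $H=B^{O(1)}$, the function $\psi$ is public, and $\alpha,\beta\in\{0,\dots,H-1\}$ encode the two players' shares, with $0$ for absent entries. Replace each table gate by one gate for each player's table and a piecewise-linear gate for $\psi$. We still have $K=O(1)$ and $L=B^{O(1)}$, so again $N=1/(\varepsilon B^{O(1)})$.

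In Lemma 7 each valuation depends on at most one term, so each agent can be simulated by one of the players. They use the same flow in every segment, run the cake protocol, and decode a random segment. This succeeds with probability above $0.63$. The answer can be checked with $O(\log B)$ bits, so two runs succeed with probability above $2/3$. ∎

*Proof of Corollary 2.* It is PPAD-hard to find an exact fixed point of a map $F:[0,1]^d\to[0,1]^d$ given by a circuit with rational constants, addition, multiplication by rational constants, maximum and minimum [5].

Since $\max\{a,b\}=a+\max\{b-a,0\}$, the map $D(z)=F(z)-z$ has a polynomial-size program. After truncation, its gates are piecewise linear with descriptions of polynomial length. A $0$-rest point of $D$ is a fixed point of $F$, because $F$ maps the cube to itself. Apply Lemma 6 with $\delta=0$, and Lemma 7 with $n=2s$ and $\varepsilon=0$. The densities are piecewise constant, and all numbers have polynomially many bits. ∎

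## 4 Discussion

### 4.1 The Tightness of the Result by Brânzei and Nisan [2]

Theorem 1 shows that the bound $O(n/\varepsilon)$ of [2] is optimal for deterministic protocols when $n\ge n_0$ and $\varepsilon\le c/n$. The linear dependence on $1/\varepsilon$ that was conjectured for four agents therefore holds for a larger constant number. For randomized protocols a polylogarithmic gap remains. It arises because the flows in Lemma 3 take polylogarithmic values, whereas the adaptive adversary needs only $0$ and $\pm1$.

### 4.2 The Result of Hollender and Rubinstein [11]

The model of [11] has Lipschitz valuations and value queries. After rescaling, our densities are at most $4n$. So for fixed $n\ge n_0$ our bounds apply in that model as well, and the polylogarithmic protocol for four agents cannot be extended to every fixed number of monotone agents.

Our constant $n_0$ is large, and we have not tried to reduce it. We do not determine the smallest number of agents for which polylogarithmically many queries fail. In particular, our results say nothing about five agents.
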